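# The exact-repair tradeoff of linear regenerating codes for all parameters

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the tradeoff between storage and repair bandwidth of linear exact-repair regenerating codes for every $(n,k,d)$. The cascade codes of Elyasi and Mohajer attain it, so their optimality conjecture holds for linear codes. Previously the tradeoff was known only for $k\le3$ and for $d=k$. We also determine the whole linear exact-repair tradeoff for clustered storage with multiple failures.

For arbitrary, possibly nonlinear, codes we prove the two extreme inequalities beyond the cut-set bound for all parameters. This settles the case $k=4$ for all $n$ and $d$.

## 1. Introduction

Fix $2\le k\le d<n$. An $(n,k,d)$ *exact-repair code* with parameters $(\alpha,\beta,B)$ stores a file of $B$ symbols on $n$ nodes of $\alpha$ symbols each, subject to two conditions.

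- Any $k$ nodes determine the file.
- The content of any node can be recovered from any $d$ other nodes, each of which sends $\beta$ symbols. The messages may depend on the helper set.

The code is *linear* if its encoding and repair maps are linear over a field. The *exact-repair region* is the closure of the cone generated by the triples $(\alpha,\beta,B)$ of all codes. The *linear region* is defined in the same way from linear codes. Determining these regions is the central problem in the theory of regenerating codes.

### Previous results

Dimakis et al. [1] proved the cut-set bound
$$B\le\sum_{i=0}^{k-1}\min\{\alpha,(d-i)\beta\},$$
which is tight for functional repair. Exact repair attains its minimum-storage (MSR) and minimum-bandwidth endpoints [2, 3], but not its interior in general [4, 5, 6]. The whole tradeoff is known in the following cases.

- **$k\le3$.** The nontrivial case $k=3$ is due to Sasidharan, Senthoor and Kumar; see [6].
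- **$d=k$.** The converse for linear codes was proved by Prakash and Krishnan [7], Elyasi, Mohajer and Tandon [8], and Duursma [9]. Tian [10] recently proved it for arbitrary codes.

Outer bounds for general parameters appear in [6, 9, 11, 12]. To my knowledge, the tradeoff has not been determined for any pair $4\le k<d$, even for linear codes.

The best known construction is the following. It is the only nontrivial coding result that we quote without proof, apart from the cut-set bound.

**Cascade codes** (Elyasi and Mohajer [13, Theorem 1]; see also Duursma, Li and Wang [14]). *For each mode $\mu\in\{1,\dots,k\}$, over every field with at least $n$ elements, there is a linear $(n,k,d)$ exact-repair code with*
$$
\alpha_\mu=\sum_{i=0}^{\mu}(d-k)^{\mu-i}\binom ki,\qquad
\beta_\mu=\sum_{i=1}^{\mu}(d-k)^{\mu-i}\binom{k-1}{i-1},\qquad
B_\mu=k\alpha_\mu-\binom{k}{\mu+1}. \tag{1}
$$

Here $0^0=1$. Elyasi and Mohajer conjectured that these codes give the optimal tradeoff.

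### New results

Throughout, put
$$r=d-k+1,\qquad \gamma=\alpha-r\beta,\qquad D=k\alpha-B .$$
Both $\gamma$ and $D$ vanish at the MSR point. Define the positive constants
$$\kappa_s=\sum_{j=2}^{s+1}r^{j-2}\binom{s-1}{j-2}\Big/\binom kj\qquad(1\le s\le k-1),$$
and for $1\le w\le k-1$ consider the inequality
$$\beta\ \ge\ \sum_{s=1}^{w}\kappa_s\,(k\gamma-sD). \tag{$F_w$}$$

**Theorem 1.** *For all $2\le k\le d<n$, the linear region consists exactly of the nonnegative triples that satisfy $D\ge\max\{0,\gamma\}$ and $(F_1),\dots,(F_{k-1})$. It is attained by space sharing between cascade codes.*

The converse holds over every field and for every sub-packetization. We write $B^*(\alpha,\beta)$ for the largest $B$ that Theorem 1 allows.

Abdrashitov, Prakash and Médard [15] study $n$ clusters of $m$ nodes each. In their model, $t$ failed nodes of one cluster are repaired from $\ell\le m-t$ local nodes and $d$ other clusters. They determined the two endpoints of the exact-repair tradeoff. We determine the rest for linear codes.

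**Theorem 2.** *For all $2\le k\le d<n$, $\ell\ge0$ and $1\le t\le m-\ell$, the linear exact-repair region of the clustered model is given by*
$$B\le \ell k\alpha+(m-\ell)\,B^*(\alpha,\beta/t).$$

For arbitrary codes, $D\ge\max\{0,\gamma\}$ and $(F_1)$ are instances of the cut-set bound. Of the remaining inequalities we prove the first and the last exactly, and all of them asymptotically.

**Theorem 3.** *Let $k\ge3$. Every exact-repair code, linear or not, satisfies:*

1. *the inequality $(F_{k-1})$;*
2. *the inequality $(F_2)$;*
3. *$k\alpha-B\ge(1-C_k/r)\,\bigl(k\alpha-B^*(\alpha,\beta)\bigr)$, where $C_k$ depends only on $k$.*

This has three consequences for arbitrary codes.

- For $k=4$ the conjecture of [13] holds in full, for all $n$ and $d$. For example, the $(6,4,5)$ region is given by
$$B\le4\alpha,\quad B\le3\alpha+2\beta,\quad 17B\le44\alpha+49\beta,\quad 9B\le16\alpha+46\beta,\quad B\le14\beta .$$
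- The cascade codes of modes $1,2,k-2,k-1,k$ are always optimal. For $k=5$ these are all the modes.
- Shah et al. [4] left open whether the cut-set value $B=(k-1)\alpha+r\beta$ is attainable for $0\le\gamma\le\beta/(r+1)$. It is attainable exactly when $\gamma\le\beta/(1+r+\dots+r^{k-2})$.

We do **not** prove $(F_w)$ for nonlinear codes when $3\le w\le k-2$. For $d>k$, that part of the conjecture remains open.

### Method

As in [7, 8], we work with the space of parity checks, in which the repair equations of each node form a subspace. The new tool is to count relations among these subspaces that remain relations after multiplication by Reed–Solomon weights. These counts satisfy three simple inequalities, and one positive combination of them gives $(F_w)$.

## 2. The cascade points and achievability

For $0\le v\le k$ let
$$q(v)=\sum_{j=2}^k r^{j-2}\binom vj\Big/\binom kj .$$
Then $q(0)=q(1)=0$ and $\kappa_s=q(s+1)-2q(s)+q(s-1)$. Hence
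$$q(v)=\sum_{1\le s<v}\kappa_s(v-s), \tag{2}$$
and, for $0\le v\le k-1$,
$$\sum_{s\le v}\kappa_s=q(v+1)-q(v),\qquad \sum_{s\le v}s\kappa_s=v\,q(v+1)-(v+1)\,q(v). \tag{3}$$

We allow $\mu=0$ in (1), which gives the trivial code $(1,0,0)$. Write $\gamma_\mu,D_\mu$ for the values of $\gamma,D$ at mode $\mu$.

**Lemma 4.** *Mode $k$ has $\gamma_k=D_k=0$ and $\beta_k>0$. For $1\le v\le k$,*
$$(\gamma_{v-1},\,D_{v-1},\,\beta_{v-1})=\binom kv\Bigl(\frac vk,\ 1,\ q(v)\Bigr). \tag{4}$$
*Moreover,*
$$\frac{k-v}{v+1}\,q(v+1)-(r-1)\,q(v)=\frac vk\qquad(0\le v\le k-1). \tag{5}$$

*Proof.* By (1), $\alpha_\mu$ and $\beta_\mu$ are the coefficients of $x^\mu$ in
$$\frac{(1+x)^k}{1-(r-1)x}\qquad\text{and}\qquad\frac{x(1+x)^{k-1}}{1-(r-1)x}.$$
Subtracting $r$ times the second series from the first gives $(1+x)^{k-1}$. So $\gamma_\mu=\binom{k-1}{\mu}$, while $D_\mu=\binom k{\mu+1}$.

Since $1-(r-1)x=(1+x)-rx$, the second series equals $\sum_{j\ge2}r^{j-2}x^{j-1}(1+x)^{k-j}$. Therefore
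$$\beta_{v-1}=\sum_{j=2}^v r^{j-2}\binom{k-j}{v-j}=\binom kv q(v).$$

For $v\ge1$, dividing $\beta_v-(r-1)\beta_{v-1}=\binom{k-1}{v-1}$ by $\binom kv$ gives (5). The case $v=0$ is trivial. ∎

By (2) and (4), **$(F_w)$ holds with equality at modes $w-1$ and $w$.**

*Proof of achievability in Theorem 1.* The linear region is closed under addition, under increasing $\alpha$ or $\beta$, and under decreasing $B$, when we work over one field of size at least $n$. Take a triple that satisfies the inequalities.

If $\gamma\le0$, use $(\alpha,\alpha/r,k\alpha)$, which is a multiple of mode $k$.

Now let $\gamma>0$. If $D>k\gamma$, increase $B$ until $D=k\gamma$; the inequalities still hold. So we may assume $w\le k\gamma/D\le w+1$ for some $w\in\{1,\dots,k-1\}$. By (4), some nonnegative combination of modes $w-1$ and $w$ has the given $\gamma$ and $D$. Its bandwidth is the right side of $(F_w)$, which is at most $\beta$. Adding a multiple of mode $k$ raises the bandwidth to $\beta$ without changing $\gamma$ or $D$. Since $(\gamma,D,\beta)$ determines $(\alpha,\beta,B)$, we are done. ∎

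## 3. Two lemmas on families of subspaces

Fix distinct elements $a_l$ of a field, one for each index $l$. Let $X=(X_l)_{l\in J}$ be a finite family of subspaces of a finite-dimensional space $V$. For $s\ge0$ define
$$
\mathcal R_s(X)=\Bigl\{(x_l)\in\bigoplus_{l\in J}X_l:\ \sum_{l\in J}a_l^{\,i}x_l=0\ \text{ for }0\le i<s\Bigr\},\qquad \varphi_s(X)=\dim\mathcal R_s(X).
$$
Thus $\varphi_0(X)=\sum_l\dim X_l$. Also $\varphi_s(X)=0$ for $s\ge|J|$, because Vandermonde matrices are invertible. This chain of spaces is an instance of the observability filtration from linear systems theory, but we need no results from that theory.

Write $X\setminus l$ for the family with $X_l$ removed. The kernel of the $l$-th coordinate map on $\mathcal R_s(X)$ is $\mathcal R_s(X\setminus l)$. Hence
$$\varphi_s(X)-\varphi_s(X\setminus l)=\dim\{x_l:\ x\in\mathcal R_s(X)\}. \tag{6}$$

**Lemma 5 (deletion).** *For $s\ge1$,*
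$$\sum_{l\in J}\bigl[\varphi_s(X)-\varphi_s(X\setminus l)\bigr]\ \ge\ (s+1)\varphi_s(X)-s\,\varphi_{s+1}(X).$$

*Proof.* On $\bigoplus X_l$ define $Tx=(a_lx_l)_l$ and $\sigma x=\sum_lx_l$. Then $\mathcal R_s=\bigcap_{i<s}\ker\sigma T^i$.

Let $E=\bigoplus_l\{x_l:x\in\mathcal R_s\}$. By (6), $\dim E$ is the left side of the claim. The space $E$ contains $\mathcal R_s$ and is $T$-invariant.

Choose $C$ with $\mathcal R_s=\mathcal R_{s+1}\oplus C$. We claim that the map
$$\mathcal R_s\oplus C^{s}\to E,\qquad (x,c_1,\dots,c_s)\mapsto x+Tc_1+\dots+T^sc_s$$
is injective. Suppose a tuple maps to zero, and let $i$ be the largest index with $c_i\neq0$. Apply $\sigma T^{s-i}$. Every term before $T^ic_i$ is killed, so $\sigma T^sc_i=0$. Then $c_i\in\mathcal R_{s+1}\cap C=0$, a contradiction. So all the $c_i$ vanish, and then $x=0$.

Therefore $\dim E\ge\varphi_s+s(\varphi_s-\varphi_{s+1})$. ∎

**Lemma 6 (transfer).** *Let $h\in J$, and let $f$ be a linear map on $V$ that is injective on $X_h$. Put $Y=(f(X_l))_{l\in J\setminus\{h\}}$. Then for $s\ge1$,*
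$$\varphi_s(X)-\varphi_s(X\setminus h)\ \le\ \varphi_{s-1}(Y)-\varphi_s(Y).$$

*Proof.* Define a linear map $\Lambda$ on $\mathcal R_{s-1}(Y)$ by
$$\Lambda(y)=\sum_{l\ne h}\frac{y_l}{a_l-a_h}.$$
The map $(z_l)\mapsto((a_l-a_h)z_l)$ embeds $\mathcal R_s(Y)$ in $\ker\Lambda$. So $\operatorname{rank}\Lambda\le\varphi_{s-1}(Y)-\varphi_s(Y)$.

Now take $x\in\mathcal R_s(X)$ and put $y_l=(a_l-a_h)f(x_l)$ for $l\ne h$. For $0\le i<s-1$,
$$\sum_{l\ne h}a_l^{\,i}y_l=f\Bigl(\sum_{l\in J}a_l^{\,i}(a_l-a_h)x_l\Bigr)=0 .$$
So $y\in\mathcal R_{s-1}(Y)$, and $\Lambda(y)=\sum_{l\neq h}f(x_l)=-f(x_h)$.

Hence $f$ embeds $\{x_h:x\in\mathcal R_s(X)\}$ in the image of $\Lambda$. The claim follows from (6). ∎

## 4. The converse for linear codes

We prove a statement slightly more general than Theorem 1 needs, because it also gives Theorem 2.

**Proposition 7.** *Let $P$ be a subspace of a finite-dimensional space $V_1\oplus\dots\oplus V_{k+r}$, with coordinate projections $\mathrm{pr}_i$. Let $\alpha,\beta,D$ be numbers with the following properties.*

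1. *For every $k$-set $K$, the vectors of $P$ supported on $K$ form a space of dimension at most $D$.*
2. *For every $l$ there is a subspace $P_l\subseteq P$ of dimension $\alpha$ such that $\mathrm{pr}_l$ is injective on $P_l$, and $\dim\mathrm{pr}_i(P_l)\le\beta$ for all $i\ne l$.*

*Put $\gamma=\alpha-r\beta$. Then $D\ge\max\{0,\gamma\}$, and $(F_w)$ holds for $1\le w\le k-1$.*

*Proof.* Clearly $D\ge0$. For $l\in K$, the vectors of $P_l$ that vanish on the $r$ coordinates outside $K$ form a space of dimension at least $\alpha-r\beta$. So $D\ge\gamma$.

Extending the field changes no dimension, so we may choose distinct $a_1,\dots,a_{k+r}$. Write $P_K=(P_l)_{l\in K}$ and $S_{h,K}=(\mathrm{pr}_h(P_l))_{l\in K}$. Choose a $k$-set $K$ and an index $h\notin K$ uniformly at random, and define
$$\pi_s=\mathbb E\,\varphi_s(P_{K\cup\{h\}}),\qquad \delta_s=\pi_s-\mathbb E\,\varphi_s(P_K),\qquad \psi_s=\mathbb E\,\varphi_s(S_{h,K}).$$
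These numbers are nonnegative. Also $\pi_{k+1}=0$ and $\psi_0\le k\beta$.

**Step 1: three inequalities.** For $1\le s\le k$ we claim
$$(k+1)\,\delta_s\ge(s+1)\pi_s-s\,\pi_{s+1}, \tag{7}$$
$$\delta_s\le\psi_{s-1}-\psi_s, \tag{8}$$
$$\pi_s-\delta_s\ge k\gamma-sD+r\psi_s. \tag{9}$$

Given the set $K\cup\{h\}$, the index $h$ is uniform in it. So (7) is Lemma 5, averaged. Inequality (8) is Lemma 6 with $f=\mathrm{pr}_h$, averaged.

For (9), fix $K$ and consider
$$\Theta:\bigoplus_{l\in K}P_l\to P^{s},\qquad (p_l)\mapsto\Bigl(\sum_{l\in K} a_l^{\,i}p_l\Bigr)_{0\le i<s}.$$
Its rank is $k\alpha-\varphi_s(P_K)$. For $h\notin K$, composing $\Theta$ with $\mathrm{pr}_h$ in each of the $s$ components gives a map of rank
$$\varphi_0(S_{h,K})-\varphi_s(S_{h,K})\le k\beta-\varphi_s(S_{h,K}).$$
By hypothesis 1, these $r$ projections of $P^s$ have a common kernel of dimension at most $sD$. Hence
$$k\alpha-\varphi_s(P_K)\le sD+\sum_{h\notin K}\bigl(k\beta-\varphi_s(S_{h,K})\bigr).$$
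Averaging over $K$ gives (9).

**Step 2: eliminating $\pi$ and $\psi$.** Divide (7) by $s(s+1)$ and telescope. Telescope (8) as well. This gives
$$\pi_s\le\sum_{v=s}^{k}\frac{(k+1)s}{v(v+1)}\,\delta_v,\qquad \psi_s\ge\sum_{v=s+1}^k\delta_v,\qquad \sum_{v=1}^k\delta_v\le k\beta .$$
Substituting the first two bounds into (9) yields
$$k\gamma-sD\ \le\ \sum_{v=s}^{k}\frac{(k+1)s}{v(v+1)}\,\delta_v-\delta_s-r\sum_{v=s+1}^k\delta_v . \tag{10}$$

**Step 3: summation.** Multiply (10) by $\kappa_s$ and sum over $1\le s\le w$. Let $A_v$ be the resulting coefficient of $\delta_v$. For $v\le w$,
$$A_v=\frac{k+1}{v(v+1)}\sum_{s\le v}s\kappa_s-\kappa_v-r\sum_{s<v}\kappa_s .$$
By (3) and then (5),
$$
A_v=\Bigl[\frac{k-v}{v+1}q(v+1)-(r-1)q(v)\Bigr]-\Bigl[\frac{k-v+1}{v}q(v)-(r-1)q(v-1)\Bigr]=\frac1k .
$$
For $v>w$, using $r\ge1$ and $\kappa_s>0$,
$$A_v=\frac{k+1}{v(v+1)}\sum_{s\le w}s\kappa_s-r\sum_{s\le w}\kappa_s\ \le\ A_w=\frac1k .$$
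Since every $\delta_v$ is nonnegative,
$$\sum_{s=1}^w\kappa_s(k\gamma-sD)\le\frac1k\sum_{v=1}^k\delta_v\le\beta .\qquad∎$$

*Proof of the converse in Theorem 1.* Keep $d+1=k+r$ nodes of a linear code over $\mathbb F$, with contents $W_i\in\mathbb F^\alpha$. Let $P$ be the space of parity checks, that is, of tuples $(p_i)$ of row vectors such that $\sum_ip_iW_i=0$ for every file.

Any $k$ nodes determine the file. So the checks supported on them form a space of dimension $k\alpha-B=D$.

Repair of node $l$ from the other $d$ nodes is an identity $W_l=\sum_{i\ne l}M_{li}W_i$ with $\operatorname{rank}M_{li}\le\beta$. Let $P_l$ consist of the checks with $p_l=u$ and $p_i=-uM_{li}$ for $i\ne l$, where $u\in\mathbb F^\alpha$. These spaces satisfy hypothesis 2, and Proposition 7 applies. ∎

## 5. Clustered storage with multiple failures

In the model of [15] there are $n$ clusters of $m$ nodes, and each node stores $\alpha$ symbols. Any $k$ clusters determine the file. Any $t$ nodes of a cluster can be recovered from the contents of any $\ell$ other nodes of that cluster, together with $\beta$ symbols from each of any $d$ other clusters.

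We do not impose the further requirement in [15] that the symbols in a cluster be independent. The converse does not need it. The construction below satisfies it whenever the nodes of the underlying code have full rank.

*Proof of Theorem 2.* **Converse.** Keep $d+1$ clusters and put $M=m-\ell$. Let $P^0$ be the space of parity checks, with one coordinate space for each cluster, and let $P=P^0\otimes\mathbb F^t$. The vectors of $P$ supported on $k$ given clusters form a space of dimension $t(km\alpha-B)$.

Use the last $\ell$ nodes of each cluster as local helpers, and index the other nodes by $\mathbb Z/M$. For $u\in\mathbb Z/M$ let $I_u=\{u,\dots,u+t-1\}$. Repair of the nodes $I_u$ in cluster $l$ gives a space $P_{l,u}\subseteq P^0$ of dimension $t\alpha$ with two properties.

- Its projection to the first $M$ nodes of cluster $l$ is exactly the coordinate space of $I_u$.
- Its projection to any other cluster has dimension at most $\beta$.

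After extending the field, choose vectors $z_u\in\mathbb F^t$ for $u\in\mathbb Z/M$, any $t$ of which are independent. Put
$$P_l=\sum_{u}P_{l,u}\otimes z_u .$$
Each of the first $M$ nodes lies in $I_u$ for exactly $t$ values of $u$, and the corresponding $z_u$ span $\mathbb F^t$. So $P_l$ projects onto the full $Mt\alpha$-dimensional coordinate space of those nodes. Since $\dim P_l\le Mt\alpha$, this projection is an isomorphism. The projection of $P_l$ to any other cluster has dimension at most $M\beta$.

Proposition 7 now gives
$$kMt\alpha-t(km\alpha-B)\le B^*(Mt\alpha,M\beta)=Mt\,B^*(\alpha,\beta/t),$$
which is the claimed bound.

**Achievability.** We use the construction of [15, 16]. Work over a sufficiently large field, and take a linear $(n,k,d)$ exact-repair code $\mathcal C$ with storage $\alpha$ and bandwidth $\beta/t$. Let $x_1,\dots,x_\ell$ be codewords of an $[n,k]$ MDS code with symbols in $\mathbb F^\alpha$. Let $x_{\ell+1},\dots,x_m\in\mathcal C$.

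Choose an invertible $m\times m$ matrix $G$ whose first $\ell$ rows generate an MDS code. Node $j$ of cluster $i$ stores the $i$-th symbol of $y_j=\sum_uG_{uj}x_u$. Then any $k$ clusters determine all the $x_u$.

Suppose node $j$ fails. Subtracting from $y_j$ a suitable combination of the $\ell$ words $y_{j'}$ of the local helpers cancels $x_1,\dots,x_\ell$ and leaves a codeword of $\mathcal C$. Repairing its missing symbol costs $\beta/t$ per helper cluster and restores node $j$. Do this for each of the $t$ failed nodes. Choosing $\mathcal C$ optimally by Theorem 1 completes the proof. ∎

## 6. Arbitrary codes

Again keep $k+r$ nodes. Let the file be uniform, let $W_i$ be the content of node $i$, and let $S_{il}$ be the message that node $i$ sends to repair node $l$. Then:

- $H(W_i)\le\alpha$ and $H(S_{il})\le\beta$;
- $H(W_K)=B$ whenever $|K|=k$;
- $S_{il}$ is a function of $W_i$, and $W_l$ is a function of $(S_{il})_{i\ne l}$.

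Write $[c]=\{1,\dots,c\}$ and $S_{iJ}=(S_{il})_{l\in J}$.

### 6.1 A recursion for auxiliary variables

For $i\notin J$ and $s\ge0$ define
$$\Phi_s(i,J)=\sup_U\Bigl[\sum_{l\in J}I(S_{il};U)-s\,I(W_i;U)\Bigr],$$
where $U$ ranges over finite random variables jointly distributed with $W_i$. Let $f_s(b)$ be the average of $\Phi_s(i,J)$ over all pairs with $|J|=b$. Then $0\le f_s(b)\le b\beta$, and $f_s(b)=0$ for $b\le s$.

The next proof combines Duursma's ordered repair bound [9] with conditionally independent auxiliary variables [17]. Tian [10] used this combination for $d=k$.

**Lemma 8.** *For $1\le c\le k$ and $s\ge1$,*
$$\sum_{b=0}^{c-1}f_{s-1}(b)\ \ge\ r f_s(c)+c\gamma-sD .$$

*Proof.* Put $A=[k]\setminus[c]$ and $R=\{k+1,\dots,k+r\}$. For each $h\in R$, generate $U_h$ from $W_h$ through an arbitrary channel, independently given the file. Put
$$Z_j=(W_A,U_R,W_{[j-1]}),\qquad \eta=H(W_{[c]}\mid Z_1)=\sum_{j=1}^c H(W_j\mid Z_j).$$
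Conditional independence gives $I(W_{[k]};U_R)\le\sum_hI(W_h;U_h)$. Hence
$$\eta\ge B-(k-c)\alpha-\sum_{h\in R}I(W_h;U_h)=c\alpha-D-\sum_{h\in R}I(W_h;U_h). \tag{11}$$

Fix $l\le c$. Given $Z_l$, the node $W_l$ is determined by $S_{l+1,l},\dots,S_{c,l}$ and the messages from $R$. Expand by the chain rule in this order. For $l<j\le c$, the variables $W_l,Z_l,S_{l+1,l},\dots,S_{j-1,l}$ are all functions of $Z_j$. Therefore
$$H(W_l\mid Z_l)\le\sum_{j=l+1}^cI(S_{jl};Z_j)+\sum_{h\in R}\bigl[\beta-I(S_{hl};U_h)\bigr]. \tag{12}$$

Sum (12) over $l\le c$, and use
$$\sum_{l<j}I(S_{jl};Z_j)\le\Phi_{s-1}(j,[j-1])+(s-1)I(W_j;Z_j),\qquad \sum_{j\le c}I(W_j;Z_j)\le c\alpha-\eta .$$
The result is
$$s\eta\le\sum_{j\le c}\Phi_{s-1}(j,[j-1])+(s-1)c\alpha+rc\beta-\sum_{h\in R}\sum_{l\le c}I(S_{hl};U_h).$$
Insert (11) and optimize each channel. This gives
$$\sum_{j\le c}\Phi_{s-1}(j,[j-1])\ge\sum_{h\in R}\Phi_s(h,[c])+c\gamma-sD .$$
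Finally, average over all labelings of the nodes. ∎

*Proof of Theorem 3(1).* With $c=s+1$, Lemma 8 reads
$$f_{s-1}(s)\ge rf_s(s+1)+(s+1)\gamma-sD .$$
Iterating for $s=1,\dots,k-1$ gives
$$\beta\ge f_0(1)\ge\sum_{j=2}^kr^{j-2}\bigl(j\gamma-(j-1)D\bigr).$$
The right side is a linear form in $(\gamma,D)$. It equals $q(v)$ at $(\gamma,D)=(v/k,1)$ for $v=k-1$ and $v=k$. By (2), so does the right side of $(F_{k-1})$. Hence the two forms coincide. ∎

*Proof of Theorem 3(3).* Let $D^*=k\alpha-B^*(\alpha,\beta)$, and assume $D<D^*$. The cut-set bound gives $D\ge\max\{0,\gamma\}$. It follows that $\gamma>0$ and $\gamma<D^*\le k\gamma$.

Put $w=\lfloor k\gamma/D^*\rfloor$. At $D^*$, this $w$ maximizes the right side of $(F_w)$. So by minimality of $D^*$, $(F_w)$ holds with equality there.

In what follows, implied constants depend only on $k$. Since $\kappa_s=r^{s-1}/\binom k{s+1}+O(r^{s-2})$, that equality gives
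$$r^{1-w}\binom k{w+1}\beta\le k\gamma-wD^*+O(D^*/r).$$
Lemma 8 and induction on $s$ give
$$f_s(c)\le r^{-s}\binom c{s+1}\beta+O(D^*/r)\qquad(s,c\le k).$$
Now apply Lemma 8 with $(s,c)=(w,k)$:
$$k\gamma-wD\le\sum_{b<k}f_{w-1}(b)\le r^{1-w}\binom k{w+1}\beta+O(D^*/r).$$
Comparing the two estimates gives $D^*-D=O(D^*/r)$. ∎

### 6.2 Proof of Theorem 3(2)

Inequality $(F_2)$ can be written as
$$(\kappa_1+2\kappa_2)B\le k\kappa_2\,\alpha+\bigl(1+kr(\kappa_1+\kappa_2)\bigr)\beta .$$
So we may replace $\alpha$ and $\beta$ by the averages of $H(W_i)$ and $H(S_{il})$.

Let $\mathbb E$ denote the average over sets $J$ of size $b$, nodes $i\notin J$ and, where it occurs, $l\in J$. Define
$$g_b=\mathbb E\,I(W_i;W_J),\qquad p_b=\mathbb E\,I(S_{il};W_J),\qquad \tau_b=b\beta-\mathbb E\,H(S_{iJ}).$$
Put $\Gamma_c=g_0+\dots+g_c$ and $L_c=\tau_1+\dots+\tau_c$.

**Step 1: linear constraints.** We claim that
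$$g_0=\tau_1=0,\qquad\Gamma_{k-1}=D, \tag{13}$$
$$g_{l-1}+\sum_{b=l}^{k-1}p_b\ge\gamma\qquad(1\le l\le k), \tag{14}$$
$$\tau_b\ge bp_b-g_b\qquad(1\le b\le k-1), \tag{15}$$
$$\binom c2\beta\ge L_{c-1}+r\tau_c+c\gamma-D+\Gamma_{k-1-c}\qquad(2\le c\le k-1). \tag{16}$$

The identity $\Gamma_{k-1}=D$ is the chain rule. Inequality (14) is (12) with $c=k$ and constant $U_R$, averaged over labelings. Inequality (15) follows from
$$\sum_{l\in J}H(S_{il}\mid W_J)\ge H(S_{iJ}\mid W_J)\ge H(S_{iJ})-I(W_i;W_J).$$

For (16) we use a trapezoid of repair messages, as in [6]. Take $A$ and $R$ as in Lemma 8. Given $W_A$, the nodes $1,\dots,c$ can be repaired in order from the messages $S_{j,[j-1]}$ for $j\le c$ and $S_{h,[c]}$ for $h\in R$. Thus
$$B-H(W_A)\le\sum_{j\le c}H(S_{j,[j-1]})+\sum_{h\in R}H(S_{h,[c]}).$$
The average of $H(W_A)$ is $(k-c)\alpha-\Gamma_{k-1-c}$. So averaging gives (16).

**Step 2: reduction to $\gamma=D=0$.** For $\mu=1,2$, consider the values
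$$(\gamma,D,\beta)=(\gamma_\mu,D_\mu,\beta_\mu),\qquad g_b=\binom b\mu,\qquad p_b=\binom{b-1}{\mu-1},\qquad \tau_b=(\mu-1)\binom b\mu .$$
They satisfy (13)–(16) with equality. For (16), use $\beta_1=1$, $\beta_2=k+r-2$ and the inclusion–exclusion identity
$$\binom{k-c}{\mu+1}=\sum_{i=0}^{\mu+1}(-1)^i\binom ci\binom{k-i}{\mu+1-i}.$$
They also satisfy $(F_2)$ with equality, and the two vectors $(\gamma_\mu,D_\mu)$ are linearly independent.

We may therefore subtract a real combination of these two solutions. It then suffices to prove that every real solution of (13)–(16) with $\gamma=D=0$ has $\beta\ge0$.

**Step 3: a maximum principle.** Fix $1\le c\le k-1$ and define
$$\omega_b=1\quad(b\le c+1),\qquad \omega_b=\frac12+\frac{c(c+1)}{2b(b-1)}\quad(b\ge c+1).$$
This sequence is positive and nonincreasing. Put $\theta_b=b\omega_b-(b-1)\omega_{b-1}$ for $b\ge1$. Then $\theta_1=1$, and
$$\theta_{b+1}+\omega_b=\begin{cases}2,&1\le b\le c,\\ 1,&b>c.\end{cases}$$
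In particular, every $\theta_b$ is nonnegative.

Multiply (14) by $\theta_l$, multiply (15) by $\omega_b$, and add all these inequalities. The $p_b$ cancel, and we obtain
$$\sum_{b=1}^{k-1}\omega_b\tau_b\ \ge\ -\Gamma_c-\Gamma_{k-1}=-\Gamma_c . \tag{17}$$
By summation by parts, the left side is a convex combination of $L_1,\dots,L_{k-1}$.

For $c=k-1$, (17) says $L_{k-1}\ge0=L_1$. So $L^*=\max_{1\le b\le k-1}L_b$ is attained at some $c^*\ge2$. Inequality (17) gives $\Gamma_c\ge-L^*$ for $1\le c\le k-1$. This also holds for $c=0$, because $L^*\ge0$.

Now apply (16) at $c^*$, using $\tau_c=L_c-L_{c-1}$:
$$\binom{c^*}2\beta\ \ge\ rL_{c^*}-(r-1)L_{c^*-1}+\Gamma_{k-1-c^*}\ \ge\ rL^*-(r-1)L^*-L^*=0 .$$
Hence $\beta\ge0$, which proves $(F_2)$. ∎

## References

1. A. G. Dimakis, P. B. Godfrey, Y. Wu, M. J. Wainwright, K. Ramchandran. Network coding for distributed storage systems. *IEEE Trans. Inf. Theory* 56 (2010).
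2. K. V. Rashmi, N. B. Shah, P. V. Kumar. Optimal exact-regenerating codes for distributed storage at the MSR and MBR points via a product-matrix construction. *IEEE Trans. Inf. Theory* 57 (2011).
3. V. R. Cadambe, S. A. Jafar, H. Maleki, K. Ramchandran, C. Suh. Asymptotic interference alignment for optimal repair of MDS codes in distributed storage. *IEEE Trans. Inf. Theory* 59 (2013).
4. N. B. Shah, K. V. Rashmi, P. V. Kumar, K. Ramchandran. Distributed storage codes with repair-by-transfer and non-achievability of interior points on the storage-bandwidth tradeoff. arXiv:1011.2361.
5. C. Tian. Rate region of the (4,3,3) exact-repair regenerating codes. arXiv:1305.2440.
6. B. Sasidharan, N. Prakash, M. N. Krishnan, M. Vajha, K. Senthoor, P. V. Kumar. Outer bounds on the storage-repair bandwidth tradeoff of exact-repair regenerating codes. arXiv:1606.04467.
7. N. Prakash, M. N. Krishnan. The storage-repair-bandwidth trade-off of exact repair linear regenerating codes for the case $d=k=n-1$. arXiv:1501.03983.
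8. M. Elyasi, S. Mohajer, R. Tandon. Linear exact repair rate region of $(k+1,k,k)$ distributed storage systems: a new approach. *Proc. ISIT*, 2015.
9. I. M. Duursma. Shortened regenerating codes. arXiv:1505.00178.
10. C. Tian. Exact storage–repair-bandwidth tradeoff for $(n,k,d=k)$ exact-repair regenerating codes. arXiv:2611.40189.
11. I. M. Duursma. Outer bounds for exact repair codes. arXiv:1406.4852.
12. S. Mohajer, R. Tandon. New bounds on the $(n,k,d)$ storage systems with exact repair. *Proc. ISIT*, 2015.
13. M. Elyasi, S. Mohajer. Cascade codes for distributed storage systems. arXiv:1901.00911.
14. I. Duursma, X. Li, H.-P. Wang. Multilinear algebra for distributed storage. arXiv:2006.08911.
15. V. Abdrashitov, N. Prakash, M. Médard. The storage vs repair bandwidth trade-off for multiple failures in clustered storage networks. arXiv:1708.05474.
16. N. Prakash, V. Abdrashitov, M. Médard. The storage vs repair-bandwidth trade-off for clustered storage systems. arXiv:1701.04909.
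17. Z. Zhang, R. W. Yeung. On characterization of entropy function via information inequalities. *IEEE Trans. Inf. Theory* 44 (1998).
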